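\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Qb}{\breve{\mathbb{Q}}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\m}{\mathfrak{m}}
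\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ot}{\mathbin{\widehat{\otimes}}}

\title[Equivariant bundles and automorphisms of $\C_p^\flat$]{Vector bundles on the Fargues--Fontaine curve\\ and the automorphisms of $\C_p^\flat$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the vector bundles on the Fargues--Fontaine curve which are equivariant under the group of all isometric automorphisms of $\C_p^\flat$, or under any open subgroup of it. For the whole group, they are equivalent to $(\varphi,N)$-modules over $\Q_p$. It follows that a $p$-adic representation of $\Gal_{\Q_p}$ is semi-stable, resp.\ de Rham, exactly when the Galois action on a modification of its vector bundle extends to the whole group, resp.\ to an open subgroup. The actions are only assumed to be continuous. The main step shows that they are automatically analytic, because $\C_p^\flat$ has endomorphisms which are not surjective.
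\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$, and put $k=\overline{\F}_p$ and $F=\C_p^\flat$.

\subsection{The symmetries of the curve}

The Fargues--Fontaine curve $X$ is built from the topological field $F$ alone, so every continuous automorphism of $F$ acts on it. In $p$-adic Hodge theory one uses only a small part of this symmetry, namely the compact group $\Gal_{\Q_p}$, which fixes the point $\infty\in X$ given by the untilt $\C_p$. The whole group is far larger. Indeed, $F$ is a completed algebraic closure of $k((t))$, and one can send $t$ to any nonzero topologically nilpotent element which is algebraic over $k((t))$.

\begin{definition}
Let $v$ be the valuation of $F$. We consider the groups
\[
\cI\subset\cG\subset\cA,
\]
where $\cA$ consists of all continuous automorphisms of $F$, the subgroup $\cG$ of those which preserve $v$, and $\cI$ of those which moreover fix $k$ pointwise. They carry the topology of pointwise convergence on $F$.
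\end{definition}

Each $g\in\cA$ multiplies $v$ by a number $\nu(g)\in\Q_{>0}$, and $\cG=\ker\nu$ is open in $\cA$. Bundles on $X$ with an action of $\Gal_{\Q_p}$ were studied by Fargues--Fontaine \cite{FF}. They include all $p$-adic Galois representations, and only special ones among them are described by $(\varphi,N)$-modules. This paper answers the corresponding question for the full symmetry group.

\begin{question}\label{question}
What are the vector bundles on $X$ with a continuous action of $\cG$, or of an open subgroup of $\cG$? Which Galois representations arise from them?
\end{question}

We have not found Question~\ref{question} formulated in the literature, and we know of no earlier classification for any open subgroup.

\subsection{Equivariant bundles and $(\varphi,N)$-modules}

To a $(\varphi,N)$-module $D$, Fargues--Fontaine attach a vector bundle $\cE(D)$ on $X$, \cite[\S10.3]{FF}. Their construction involves only the valued field $F$, so $\cE(D)$ is $\cG$-equivariant. We prove that nothing else occurs.

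\begin{theorem}[Corollary~\ref{cor:full}]\label{intro:full}
The functor $D\mapsto\cE(D)$ is an equivalence from $(\varphi,N)$-modules over $\Q_p$ to $\cG$-equivariant vector bundles on $X$.
\end{theorem}

For open subgroups one has to add descent data, as one does for potentially semi-stable representations.

\begin{theorem}[Theorem~\ref{thm:main}]\label{intro:open}
Let $H\subset\cA$ be a subgroup such that $H\cap\cI$ is open in $\cI$. Then $H$-equivariant vector bundles on $X$ are equivalent to $(\varphi,N,H)$-modules over $\Qb$, in the sense of Definition~\ref{def:modules}. On each such module, an open subgroup of $\cI$ acts trivially.
\end{theorem}

Two earlier classifications are close to these statements.

\begin{remark}\
\begin{itemize}
\item Ansch\"utz \cite{Ans} showed that a vector bundle which is given on the relative curves $X_S$, compatibly for all perfectoid spaces $S$ over $k$, comes from an isocrystal.
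\item Ansch\"utz, Bosco, Le Bras, Rodr\'iguez Camargo and Scholze \cite[Theorem 7.1.1, Proposition 7.5.1]{ABLRS} showed that vector bundles on the analytic de Rham stack of $X$ are $(\varphi,N)$-modules. Such a bundle amounts to a bundle on $X$ with a descent datum along the overconvergent diagonal.
\end{itemize}
In both cases the extra structure is analytic by definition. An action of $H$ only provides isomorphisms indexed by a totally disconnected set of $F$-valued points, and a continuous function on such a set is usually far from analytic. Bridging this gap is the main task of the present paper. Our proof does not depend on either result.
\end{remark}

\subsection{Semi-stable and de Rham representations}

Let $E/\Q_p$ be a finite extension and $V$ a $p$-adic representation of $\Gal_E\subset\cG$. Given a subgroup $H\supset\Gal_E$ of $\cG$, we say that $V$ \emph{extends to $H$} if $V\otimes\cO_X$ is a $\Gal_E$-equivariant modification at $\infty$ of an $H$-equivariant vector bundle.

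\begin{theorem}[Theorem~\ref{thm:galois}]\label{intro:galois}\
\begin{enumerate}
\item $V$ is semi-stable if and only if it extends to the group of all $g\in\cG$ which fix the residue field of $E$ pointwise.
\item $V$ is de Rham if and only if it extends to some open subgroup of $\cG$.
\end{enumerate}
\end{theorem}

The $p$-adic monodromy theorem is used only here, to replace ``potentially semi-stable'' by ``de Rham'' in (2).

\subsection{From continuity to analyticity}

Let us explain where the analyticity comes from. By a theorem of Matignon--Reversat \cite{MR} and Kedlaya--Temkin \cite{KT}, there is an endomorphism $\iota$ of $F$ whose image $F_0$ is a proper subfield. One can arrange that $\iota$ is a pointwise limit of elements $g_n$ of a prescribed open subgroup of $\cI$. Conjugation by $g_n$ then contracts the group $\Aut(F/F_0)$ to the identity. As in Mautner's lemma \cite{Mau}, this forces a continuous cocycle to become a coboundary $h\mapsto b-hb$ on that group.\footnote{The idea of studying representations of the automorphism group of an algebraically closed field through the endomorphisms of the field appears, for discrete fields, in the work of Rovinsky \cite{Rov}.}

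Now $t$ lies at positive distance from $F_0$. Hence its orbit under $\Aut(F/F_0)$ is dense in a disc, and $hb$ is an \emph{analytic} function of the point $ht$ of this disc. Together with the Galois group of $k((t))$, the group $\Aut(F/F_0)$ fills a neighbourhood of the identity in $\cI$. Thus the cocycle is analytic near the identity, and one can integrate it. The only function which has to be adjoined in the process is $\log[t]$, and this accounts for the operator $N$.

\subsection{Plan of the paper}

Section~\ref{sec:groups} concerns the group $\cI$ itself. It constructs the contracting sequences, and shows that $p$-adic representations of open subgroups are trivial near the identity. Section~\ref{sec:cocycles} proves the analyticity of cocycles with values in period rings, and deduces a Poincar\'e lemma. The three theorems above are proved in Section~\ref{sec:bundles}.

\subsection{Conventions and notations}

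We write $\cO_F$ and $\m_F$ for the valuation ring of $F$ and its maximal ideal; the value group is $\Q$. We identify $k$ with the algebraic closure of $\F_p$ in $F$, so that $\cA$ acts on $\Qb=W(k)[1/p]$. Cocycles satisfy $c(gg')=c(g)+g\,c(g')$. Completed tensor products are taken over $\Q_p$.

\section{The automorphism group of $\C_p^\flat$}\label{sec:groups}

In this section we describe the neighbourhoods of the identity in $\cI$ and draw the consequences for its representations.

\subsection{Parameters}

\begin{definition}
A \emph{parameter} is a nonzero $t\in\m_F$ such that the algebraic closure of $k((t))$ is dense in $F$. For a parameter $t$ and $r>0$, we put
\[
\DD(r)=\{\epsilon\in F: v(\epsilon-1)\geq r\},\qquad U(t,r)=\{g\in\cI: gt/t\in\DD(r)\}.
\]
We let $G_t$ be the stabilizer of $t$ in $\cI$.
\end{definition}

The set $U(t,r)$ is an open subgroup of $\cI$, and $G_t$ is the absolute Galois group of $k((t))$. The element $p^\flat$ is a parameter. If $t$ is a parameter, so is every nonzero $s\in\m_F$ which is algebraic over $k((t))$, since $k((t))(s)$ is finite over $k((s))$. In particular, parameters are dense in $\m_F$.

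\begin{lemma}\label{lem:parameters}
Let $t$ be a parameter.
\begin{enumerate}
\item For every nonzero $a\in\m_F$ there is a $k$-linear embedding $F\to F$ which sends $t$ to $a$ and multiplies $v$ by $v(a)/v(t)$. It is bijective if and only if $a$ is a parameter.
\item The set $\{gt/t: g\in U(t,r)\}$ is dense in $\DD(r)$.
\item Every open subgroup $U\subset\cI$ contains $U(s,r)$ for some parameter $s$ and some $r$. If $G_t\subset U$, one can take $s=t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), extend the isomorphism $k((t))\to k((a))$ to the algebraic closures in $F$ and complete. Part (2) follows from (1) and the density of parameters.

For (3), the separable closure of $k((t))$ is dense in $F$. So there are a finite Galois extension $k((s))$ of $k((t))$ and finitely many elements of it such that $U$ contains every $g\in\cI$ which moves these elements sufficiently little. For $g\in U(s,r_1)$ and $y\in k((s))$ we have $v(gy-y)\geq v(y)+r_1$. Hence $U(s,r_1)\subset U$ for large $r_1$.

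Suppose that $G_t\subset U$, and let $P\in k[[t]][T]$ be the minimal polynomial of $s$. If $g\in U(t,r)$, then $gs$ is a root of $gP$, so $v(P(gs))\geq r$. Thus $v(gs-\sigma s)\geq r/\deg P$ for some $\sigma\in G_t$. For large $r$ this gives $\sigma^{-1}g\in U(s,r_1)$, and so $g\in U$.
\end{proof}

\subsection{Small subfields and contracting sequences}

\begin{definition}
A \emph{small subfield} is a complete algebraically closed subfield $F_0\subsetneq F$ on which $v$ is nontrivial. We write $\cI_{F_0}\subset\cI$ for the subgroup fixing $F_0$ pointwise. For $y\in F\setminus F_0$ we put
\[
\delta(y,F_0)=\sup_{a\in F_0}v(y-a)-v(y).
\]
\end{definition}

A small subfield contains $k$, has value group $\Q$, and contains no parameter. The number $\delta(y,F_0)$ is finite because $F_0$ is closed. We will use the following existence result.

\begin{theorem}[{\cite{MR}, \cite[Theorem 1.2]{KT}}]\label{thm:KT}
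There is a continuous $k$-linear field homomorphism $F\to F$ which is not surjective. In particular, small subfields exist.
\end{theorem}

\begin{lemma}\label{lem:factor}
Let $F_0$ be a small subfield, $t$ a parameter, and $r>\delta(t,F_0)$. Then $U(t,r)\subset\cI_{F_0}\cdot G_t$.
\end{lemma}

\begin{proof}
Let $g\in U(t,r)$. For every $a\in F_0$ we have $v(gt-t)>v(t-a)$, and therefore $v(gt-a)=v(t-a)$. As $F_0$ is algebraically closed, the $F_0$-linear isomorphism $F_0(t)\to F_0(gt)$ sending $t$ to $gt$ is an isometry. Both $t$ and $gt$ are parameters, so both fields have completed algebraic closure $F$. The isomorphism thus extends to an element $h\in\cI_{F_0}$, and $h^{-1}g\in G_t$.
\end{proof}

\begin{proposition}\label{prop:contract}
Let $t$ be a parameter and $U\subset\cI$ an open subgroup containing $G_t$. There are a small subfield $F_0$, a sequence $(g_n)$ in $U$, and $r>0$ with the following properties.
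\begin{enumerate}
\item $g_m^{-1}g_n\to1$ as $m,n\to\infty$.
\item $g_n^{-1}hg_n\to1$ for every $h\in\cI_{F_0}$.
\item Every $g\in U(t,r)$ is a product $h\sigma$ with $h\in\cI_{F_0}\cap U$ and $\sigma\in G_t$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:parameters}(3), $U$ contains some $U(t,r_0)$. Take a small subfield $F_1$ and $a\in F_1$ with $v(a)=v(t)$. Choose a parameter $t'$ with $a/t'\in\DD(r_0)$, and an element of $\cI$ sending $t'$ to $t$. After applying this element to $F_1$ and $a$, we may assume that $a/t\in\DD(r_0)$. Let $\iota\colon F\to F$ be a $k$-linear isometric embedding with $\iota t=a$. Its image $F_0$ lies in $F_1$, so it is a small subfield.

Write the separable closure of $k((t))$ as an increasing union of finite extensions $k((s_n))$. Choose parameters $s_n'$ with $s_n'/\iota s_n\in\DD(r_0+n)$, and $g_n\in\cI$ with $g_ns_n=s_n'$. Then $v(g_ny-\iota y)\geq v(y)+r_0+n$ for all $y\in k((s_n))$. Hence $g_n\in U(t,r_0)$, and $g_n\to\iota$ pointwise on $F$. For $y\in F$ and $h\in\cI_{F_0}$ we have
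\[
v(g_m^{-1}g_ny-y)=v(g_ny-g_my),\qquad v(g_n^{-1}hg_ny-y)=v(hg_ny-g_ny).
\]
Both tend to infinity, the second because $h\iota y=\iota y$. This proves (1) and (2). Part (3) holds for any $r>\max(r_0,\delta(t,F_0))$ by Lemma~\ref{lem:factor}, since $h=g\sigma^{-1}$ then lies in $U$.
\end{proof}

\subsection{$p$-adic representations}

The next statement will take care of semi-stable bundles. The use of the field of norms in its proof is taken from the proof of Tsuzuki's theorem in \cite[Proposition 7.5.1]{ABLRS}.

\begin{proposition}\label{prop:lie}
Let $U\subset\cI$ be an open subgroup. Every continuous homomorphism $\rho$ from $U$ to a $p$-adic Lie group has open kernel.
\end{proposition}

\begin{proof}
Shrinking $U$, we may assume that the target is compact, hence profinite. The intersection of $U$ with the inertia group of $\Q_p$ is $\Gal_L$ for a finite extension $L/\Qb$. Let $L_\infty/L$ be the extension cut out by $\rho$ and the cyclotomic character. It is an infinite, totally ramified $p$-adic Lie extension, hence strictly arithmetically profinite by Sen's theorem \cite{Sen}. By \cite[2.1.3, 4.3.4]{Win}, the tilt of $\widehat{L}_\infty$ is the completed perfection of a field $k((t))$. The tilting equivalence shows that $t$ is a parameter and that $G_t=\Gal_{L_\infty}$. Thus $G_t\subset\ker\rho$.

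Apply Proposition~\ref{prop:contract} to $t$ and $U$. For $h\in\cI_{F_0}\cap U$, the conjugates $\rho(g_n)^{-1}\rho(h)\rho(g_n)$ tend to $1$. A profinite group has a basis of open normal subgroups, so $\rho(h)=1$. Hence $\rho$ is trivial on $U(t,r)$.
\end{proof}

\begin{proposition}\label{prop:trivial}
Every continuous homomorphism $\rho\colon\cI\to\GL_n(\Q_p)$ is trivial.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:lie}, $\ker\rho$ contains some $U(t,r)$. Let $a\in F$ have valuation $v(t)$, and choose a parameter $t'$ with $t'/a\in\DD(r)$. The stabilizer of $a$ lies in $U(t',r)$, which is conjugate to $U(t,r)$. It follows that $\ker\rho$ contains $\cI_{F_0}$ for \emph{every} small subfield $F_0$.

Next, $\delta(t,F_0)$ can be made arbitrarily small. Indeed, start with any $F_0$, and let $y=a\,t^{1/p^j}$, with $a\in F_0$ chosen so that $v(y)=v(t)$. Then $\delta(y,F_0)=p^{-j}\delta(t,F_0)$. This number does not change if we replace $y$ by a sufficiently close parameter, and we can then move that parameter to $t$ by an element of $\cI$. By Lemma~\ref{lem:factor} we conclude that
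\begin{equation}\label{eq:kernel}
\{g\in\cI: gt/t\in1+\m_F\}\subset\ker\rho.
\end{equation}

Let $\tau\colon\cI\to\Hom(\Q,k^\times)$ be the tame character, so that $\tau(g)(v(y))$ is the residue class of $gy/y$. It is surjective: after choosing compatible roots of $t$, any character $\chi$ defines an isometric automorphism $t^\alpha\mapsto\chi(v(t^\alpha))t^\alpha$ of $k[t^{\Q}]$, which extends to $F$. By \eqref{eq:kernel}, $\rho$ factors through $\tau$, so its image is divisible. Since $k^\times$ is torsion, \eqref{eq:kernel} also shows that the image is torsion. Torsion elements of $\GL_n(\Q_p)$ have bounded order, so the image is trivial.
\end{proof}

\section{Cocycles with values in period rings}\label{sec:cocycles}

The goal of this section is Theorem~\ref{thm:poincare}, which computes the cohomology of $\cI$ near the identity, in degrees $0$ and $1$, with coefficients in the period rings of the curve.

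\subsection{Period rings}\label{ss:rings}

By an \emph{interval} we mean $I=[s_1,s_2]$ with rational $0<s_1<s_2$. Let $K\subset F$ be a complete perfect subfield whose algebraic closure is dense, and let $\varpi\in K$ be a pseudo-uniformizer. We let $B_I(K)$ be the completion of $W(\cO_K)[1/p[\varpi]]$ for
\[
v_I\Big(\sum_n[y_n]p^n\Big)=\min_{s\in I}\ \min_n\ \big(n+s\,v(y_n)\big),
\]
and we put $B_I=B_I(F)$. Frobenius and $g\in\cA$ induce isomorphisms $\varphi\colon B_{pI}\to B_I$ and $g\colon B_{\nu(g)I}\to B_I$. The group $\cG$ acts on $B_I$ continuously and by isometries. We need three standard facts.

\begin{enumerate}
\item[(B1)] The ring $B_I$ is a principal ideal domain with infinitely many maximal ideals. Each is the kernel of a map $\theta\colon B_I\to C$ onto an algebraically closed untilt of $F$, and $v_p(\theta[y])=s\,v(y)$ for some $s\in I$, \cite[Th\'eor\`eme 2.5.1]{FF}.
\item[(B2)] One has $B_I^{\Gal_K}=B_I(K)$ and $H^1_{\mathrm{cont}}(\Gal_K,B_I)=0$, \cite[\S7.1]{FF}.\footnote{This is Tate's argument \cite{Tat}. For every finite Galois extension $L/K$, the trace $W(\m_L)\to W(\m_K)$ is surjective, so $B_I(L)$ has an element of trace $1$ whose norm is bounded independently of $L$.}
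\item[(B3)] For a parameter $t$, put $x=[t]$ and $A_I=B_I^{G_t}$. Then $A_I$ consists of the convergent series $\sum_{\alpha\in\Z[1/p]}a_\alpha x^\alpha$ with $a_\alpha\in\Qb$, and $v_I$ of such a series is the minimum of the $v_I(a_\alpha x^\alpha)$. This is the explicit form of $B_I(K)$ for the completed perfection $K$ of $k((t))$.
\end{enumerate}

The logarithm series defines a homomorphism $\log[\cdot]\colon\cO_F^\times\to B_I$, trivial on $k^\times$. Let $B_{I,\log}$ be the universal $B_I$-algebra in which it extends to $F^\times$. For any parameter $t$, this is the polynomial ring over $B_I$ in $\lambda=\log[t]$. We set
\[
\varphi\log[y]=p\log[y],\qquad g\log[y]=\log[gy],\qquad N\log[y]=-v(y),
\]
where $N$ is a $B_I$-linear derivation. Then $N\varphi=p\varphi N$ and $Ng=\nu(g)gN$. The polynomials of degree at most $n$ form a Banach space $B_{I,\log}^{\leq n}$, on which $\cG$ acts continuously. Each $U(t,r)$ acts on it by uniformly bounded operators, because $\log[\cdot]$ is bounded on $\DD(r)$.

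\subsection{Analytic functions of $gt/t$}

We now make precise what it means for a function of $g$ to be analytic.

\begin{definition}
For $m\geq0$, let $\Lambda_m^+$ be the $p$-adic completion of
\[
\Z_p[u,w^{1/p^\infty}]/(w^{1/p^m}-1-pu),
\]
and let $\Lambda_m=\Lambda_m^+[1/p]$.
\end{definition}

The Banach algebra $\Lambda_m$ has the orthonormal basis $u^jw^\beta$, with $j\geq0$ and $\beta\in\Z[1/p]\cap[0,p^{-m})$. It contains $w^{-1}$ and $\log w=p^m\log(1+pu)$. There are transition maps $\Lambda_m\to\Lambda_{m+1}$ preserving all $w^\beta$. There is also a map $f(w)\mapsto f(w_1w_2)$ from $\Lambda_m$ to $\Lambda_m\ot\Lambda_m$, which sends $u$ to $u_1+u_2+pu_1u_2$.

Suppose that $r\cdot\min I\geq p^m$, and let $\epsilon\in\DD(r)$. As $[y]-1\equiv[y-1]$ modulo $p$, we have $v_I([\epsilon^{1/p^m}]-1)\geq1$. So $w^\beta\mapsto[\epsilon^\beta]$ defines a contractive homomorphism
\[
B_I\ot\Lambda_m\to B_I,\qquad f\mapsto f(\epsilon),
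\]
and $f(\epsilon)$ depends continuously on $\epsilon$. The same applies in several variables, and to polynomials in $\lambda$, coefficient by coefficient. Whenever we evaluate on $\DD(r)$, it is understood that $r$ is this large.

\begin{lemma}[Identity principle]\label{lem:identity}
Let $f\in B_I\ot\Lambda_m^{\widehat{\otimes}d}$ vanish on a dense subset of $\DD(r)^d$. Then $f$ maps to zero in $B_I\ot\Lambda_{m'}^{\widehat{\otimes}d}$ as soon as $p^{m'}\geq r\cdot\max I$.
\end{lemma}

\begin{proof}
By continuity $f$ vanishes on $\DD(r)^d$. By (B1), it suffices to show that for each $\theta\colon B_I\to C$ the image $f_\theta$ of $f$ in $R=C\ot\Lambda_{m'}^{\widehat{\otimes}d}$ is zero.

A $C$-point of $R$ is given by $w_i^\beta\mapsto\theta[\epsilon_i^\beta]$, for elements $\epsilon_i\in C^\flat=F$ such that $\theta[\epsilon_i^{1/p^{m'}}]\equiv1$ modulo $p$. This congruence means that $s\,v(\epsilon_i-1)\geq p^{m'}$, with $s$ as in (B1). Hence $\epsilon_i\in\DD(r)$, and $f_\theta$ vanishes at every $C$-point.

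The ring $R$ is the completed union of the classical affinoid algebras generated by the $u_i$ and $w_i^{1/p^j}$, and every $C$-point of one of these algebras extends to $R$. So the spectral seminorm of $R$ is the supremum over its $C$-points. Finally, $R$ is the ring of functions on the rational subset $\{|w_i^{1/p^{m'}}-1|\leq|p|\}$ of a perfectoid torus. It is therefore perfectoid, \cite[Theorem 6.3]{Sch}, and its spectral seminorm is a norm.
\end{proof}

Fix a parameter $t$. On $A_I[\lambda]$, the action of $\cI$ near the identity is visibly analytic. Namely, define a continuous $\Qb$-linear map
\[
\Delta\colon A_I[\lambda]\to(A_I\ot\Lambda_m)[\lambda],\qquad x^\alpha P(\lambda)\mapsto x^\alpha w^\alpha P(\lambda+\log w),
\]
where $P\in\Qb[\lambda]$. Then
\begin{equation}\label{eq:orbit}
gf=(\Delta f)(gt/t)\qquad\text{for }f\in A_I[\lambda],\ g\in U(t,r).
\end{equation}

\subsection{Automatic analyticity}

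The following lemma gives an analogue of \eqref{eq:orbit} for the group $\cI_{F_0}$, on a much larger ring.

\begin{lemma}\label{lem:orbit}
Let $F_0$ be a small subfield, and let $b\in B_{I,\log}$ be fixed by $G_t\cap\cI_{F_0}$. There are $m$, $r$ and $\Phi\in(B_I\ot\Lambda_m)[\lambda]$ such that $hb=\Phi(ht/t)$ for all $h\in\cI_{F_0}\cap U(t,r)$.
\end{lemma}

\begin{proof}
The group $G_t$ fixes $\lambda$, and $h\lambda=(\lambda+\log w)(ht/t)$. So we may assume that $b\in B_I$. Let $K$ be the closure of $F_0(t^{1/p^\infty})$ in $F$. Then $\Gal_K=G_t\cap\cI_{F_0}$, and $b\in B_I(K)$ by (B2).

\textit{Step 1: characteristic $p$.} Choose $\pi\in F^\times$ with $v(\pi)>\delta(t,F_0)$, and let $S^+=\cO_F\langle Z^{1/p^\infty}\rangle$ and $S=S^+[1/t]$. Consider the $F_0$-linear homomorphism $j\colon F_0[t^{1/p^\infty}]\to S$ with $j(t)=t(1+\pi Z)$. For $a\in F_0$ we have
\[
\frac{j(t-a)}{t-a}=1+\frac{t\pi}{t-a}\,Z\in(S^+)^\times.
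\]
Every nonzero element of $F_0(t^{1/p^\infty})$ is a $p$-power root of a product of constants and factors $(t-a)^{\pm1}$. Hence $j$ extends to an isometric homomorphism $K\to S$, and $j(y)/y\in S^+$ for all $y\in K^\times$. Let $h\in\cI_{F_0}$, and suppose that $\epsilon=ht/t$ lies in $\DD(v(\pi))$. Then specializing $Z$ to $(\epsilon-1)/\pi$ sends $j(y)$ to $hy$, because both maps are continuous $F_0$-linear homomorphisms which agree on $t$.

\textit{Step 2: Witt vectors.} Choose $m$ with $p^m\geq v(\pi)\cdot\max I$, and $r$ with $r\cdot\min I\geq p^m$. The limits
\[
z^{1/p^i}=\lim_{l\to\infty}\big(w^{1/p^{i+l}}-1\big)^{p^l}\in\Lambda_m^+
\]
form a compatible system of roots, and $z^\gamma(\epsilon)=[(\epsilon-1)^\gamma]$ for $\epsilon\in\DD(r)$ and $\gamma\in\Z[1/p]_{\geq0}$. Moreover $z^{1/p^m}\equiv w^{1/p^m}-1\equiv0$ modulo $p$, so $p^{\lfloor p^m\gamma\rfloor}$ divides $z^\gamma$. By the choice of $m$, all the elements $[\pi^{-\gamma}]z^\gamma$ of $B_I\ot\Lambda_m$ have valuation at least $-1$.

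An element of $W(S^+)$ is a series $f=\sum_\gamma f_\gamma[Z^\gamma]$, where $f_\gamma\in W(\cO_F)$ tends to zero in the $(p,[t])$-adic topology. Thus
\[
\kappa(f)=\sum_\gamma f_\gamma\,[\pi^{-\gamma}]z^\gamma\in B_I\ot\Lambda_m
\]
converges and has valuation at least $-1$. Its value at $\epsilon$ is the specialization of $f$ at $Z=(\epsilon-1)/\pi$.

\textit{Step 3: conclusion.} For $b=\sum_n[y_n]p^n\in W(\cO_K)[1/p[t]]$, put
\[
\Phi_b=\sum_{n,\ y_n\neq0}[y_n]p^n\,\kappa\big([j(y_n)/y_n]\big).
\]
This has valuation at least $v_I(b)-1$. By the first two steps, $\Phi_b(ht/t)=\sum_n[hy_n]p^n=hb$. A general element of $B_I(K)$ is a convergent sum $\sum_ib_i$ of elements of this form, and we take $\Phi=\sum_i\Phi_{b_i}$.
\end{proof}

\begin{proposition}\label{prop:analytic}
Let $c\colon U(t,r_0)\to B_{I,\log}^{\leq n}$ be a continuous cocycle which vanishes on $G_t$. There are $m$, $r$ and $\Psi\in(A_I\ot\Lambda_m)[\lambda]$ such that $c(g)=\Psi(gt/t)$ for all $g\in U(t,r)$, and
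\begin{equation}\label{eq:cocycle}
\Psi(w_1w_2)=\Psi(w_1)+\Delta_1\Psi(w_2)
\end{equation}
in $(A_I\ot\Lambda_m\ot\Lambda_m)[\lambda]$. Here $\Delta_i$ denotes $\Delta$ with the variable $w_i$, applied to the coefficients.
\end{proposition}

\begin{proof}
Take $F_0$ and $(g_i)$ from Proposition~\ref{prop:contract}, for $U=U(t,r_0)$. As $U$ acts by uniformly bounded operators,
\[
c(g_j)-c(g_i)=g_i\,c(g_i^{-1}g_j)
\]
tends to zero. Let $b=\lim c(g_i)$. For $h\in\cI_{F_0}\cap U$, the expression
\[
c(h)+h\,c(g_i)-c(g_i)=g_i\,c(g_i^{-1}hg_i)
\]
tends to zero as well. Hence $c(h)=b-hb$. In particular $b$ is fixed by $G_t\cap\cI_{F_0}$, so Lemma~\ref{lem:orbit} applies to it and gives some $\Phi$. For large $r$, any $g\in U(t,r)$ is a product $h\sigma$ as in Proposition~\ref{prop:contract}(3), and then $c(g)=c(h)$ and $gt=ht$. Therefore $\Psi=b-\Phi$ satisfies $c(g)=\Psi(gt/t)$ on $U(t,r)$.

So far $\Psi$ has coefficients in $B_I$. Let $\sigma\in G_t$ act on these coefficients. For $g\in U(t,r)$ and $\epsilon=gt/t$ we have
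\[
(\sigma\Psi)(\sigma\epsilon)=\sigma\,c(g)=c(\sigma g)=\Psi(\sigma\epsilon).
\]
By Lemmas~\ref{lem:parameters}(2) and~\ref{lem:identity}, we get $\sigma\Psi=\Psi$ after increasing $m$ by an amount independent of $\sigma$. The coefficients of $\Psi$ in the orthonormal basis then lie in $A_I$. We increase $r$ accordingly.

Finally, let $g,g'\in U(t,r)$, and put $\epsilon_1=gt/t$ and $\epsilon_2=g(g't/t)$. Then $gg't/t=\epsilon_1\epsilon_2$. By \eqref{eq:orbit}, the relation $c(gg')=c(g)+g\,c(g')$ says that \eqref{eq:cocycle} holds at $(\epsilon_1,\epsilon_2)$. These pairs are dense in $\DD(r)^2$, so \eqref{eq:cocycle} holds after increasing $m$ and $r$ once more.
\end{proof}

\subsection{A Poincar\'e lemma}

To solve \eqref{eq:cocycle} we combine a normalized trace, as in \cite{Tat}, with differentiation at $w=1$.

\begin{construction}\label{con:T}
Let $\mu\colon\Lambda_m\to\Q_p$ be the continuous linear form
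\[
\mu\Big(\sum_{0\leq\beta<p^{-m}}f_\beta(u)w^\beta\Big)=f_0(0)+p^{-m-1}f_0'(0),
\]
and let $T=\mu\circ(\Delta-1)$, an endomorphism of $A_I[\lambda]$. For $\alpha\in p^{-m}\Z$ we have $w^\alpha=(1+pu)^{p^m\alpha}$, and $\log w=p^{m+1}u+\cdots$. For all other $\alpha$, the element $w^\alpha(\log w)^i$ has no component with $\beta=0$. Hence
\begin{equation}\label{eq:T}
T\big(x^\alpha P(\lambda)\big)=
\begin{cases}
x^\alpha\big(\alpha P(\lambda)+P'(\lambda)\big)&\text{if }\alpha\in p^{-m}\Z,\\
-x^\alpha P(\lambda)&\text{otherwise.}
\end{cases}
\end{equation}
In particular, $T$ commutes with $\Delta$, and $\ker T=\Qb$.
\end{construction}

\begin{theorem}\label{thm:poincare}\
\begin{enumerate}
\item An element of $B_{I,\log}$ which is fixed by an open subgroup of $\cI$ lies in $\Qb$.
\item Let $J$ be an interval whose interior contains $I$, and let $c\colon U\to B_{J,\log}^{\leq n}$ be a continuous cocycle on an open subgroup of $\cI$. There is $b\in B_{I,\log}$ such that $c(g)=gb-b$ for all $g$ in an open subgroup of $U$.
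\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:parameters}(3), we may assume in both parts that the open subgroup is of the form $U(t,r_0)$.

(1) An invariant element $b$ lies in $A_I[\lambda]$. By \eqref{eq:orbit} and Lemma~\ref{lem:identity}, we have $(\Delta-1)b=0$ for large $m$. So $Tb=0$, and $b\in\Qb$.

(2) The group $G_t$ fixes $\lambda$. By (B2), we may therefore subtract a coboundary and assume that $c$ vanishes on $G_t$. Let $\Psi\in(A_J\ot\Lambda_m)[\lambda]$ be as in Proposition~\ref{prop:analytic}. The left side of \eqref{eq:cocycle} is symmetric in $w_1$ and $w_2$, so
\[
(\Delta_1-1)\Psi(w_2)=(\Delta_2-1)\Psi(w_1).
\]
Applying $\mu$ in the variable $w_2$ gives
\begin{equation}\label{eq:homotopy}
(\Delta-1)\mu(\Psi)=T\Psi.
\end{equation}

We claim that $Tb=\mu(\Psi)$ has a solution $b\in A_I[\lambda]$. We solve it separately for each power $x^\alpha$, using \eqref{eq:T}. If $\alpha\notin p^{-m}\Z$ we change the sign, and if $\alpha=0$ we integrate in $\lambda$. In the remaining cases we apply
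\[
\Big(\alpha+\frac{d}{d\lambda}\Big)^{-1}=\sum_{i=0}^{e}(-1)^i\alpha^{-i-1}\frac{d^i}{d\lambda^i},
\]
where $e$ is the degree of $\mu(\Psi)$ in $\lambda$. This lowers valuations by at most $(e+1)\max(0,\log_p|\alpha|)$, where $|\alpha|$ is the real absolute value. On the other hand, $v_I(x^\alpha)\geq v_J(x^\alpha)+\eta|\alpha|$ for some $\eta>0$. So the resulting series converges in $A_I[\lambda]$, which proves the claim.

Put $\Psi'=\Psi-(\Delta-1)b$. By \eqref{eq:homotopy} we have $T\Psi'=0$, so $\Psi'\in\Qb\ot\Lambda_m$. The element $(\Delta-1)b$ satisfies \eqref{eq:cocycle}, and hence so does $\Psi'$. For $\Psi'$ this equation reads
\[
\Psi'(w_1w_2)=\Psi'(w_1)+\Psi'(w_2).
\]
Write $\Psi'=\sum_\beta f_\beta(u)w^\beta$. The left side involves only the monomials $w_1^\beta w_2^\beta$, so $f_\beta=0$ for $\beta\neq0$. Then $f_0(u_1+u_2+pu_1u_2)=f_0(u_1)+f_0(u_2)$, which forces $\Psi'=a\log w=(\Delta-1)(a\lambda)$ for some $a\in\Qb$. Thus $\Psi=(\Delta-1)(b+a\lambda)$, and \eqref{eq:orbit} finishes the proof.
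\end{proof}

\section{Equivariant vector bundles}\label{sec:bundles}

We now combine the two previous sections with the classification of vector bundles on $X$. Throughout, $H\subset\cA$ is a subgroup such that $H\cap\cI$ is open in $\cI$.

\subsection{Statement of the classification}

We view a vector bundle $\cE$ on $X$ as a family of finite free $B_I$-modules $\cE_I$, compatible with restriction, together with semilinear bijections $\varphi\colon\cE_{pI}\to\cE_I$.

\begin{definition}\label{def:modules}\
\begin{enumerate}
\item An \emph{$H$-equivariant vector bundle} is a vector bundle $\cE$ with an action of $H$ by semilinear maps $g\colon\cE_{\nu(g)I}\to\cE_I$, commuting with restriction and with $\varphi$, such that $H\cap\cG$ acts continuously on each $\cE_I$.
\item A \emph{$(\varphi,N,H)$-module} is a finite-dimensional $\Qb$-vector space $D$ with a Frobenius-semilinear bijection $\varphi$, a linear endomorphism $N$, and a continuous semilinear action of $H$, such that
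\[
N\varphi=p\varphi N,\qquad g\varphi=\varphi g,\qquad Ng=\nu(g)gN.
\]
\end{enumerate}
\end{definition}

In (2), the group $H\cap\cI$ acts through $\Aut(D,\varphi)$, which is the group of units of a finite-dimensional $\Q_p$-algebra. By Proposition~\ref{prop:lie}, an open subgroup of $\cI$ acts trivially on $D$.

Given such a module $D$, we define an $H$-equivariant vector bundle by
\[
\cE(D)_I=(D\otimes_{\Qb}B_{I,\log})^{N=0}.
\]
Since $N$ is nilpotent on $D$, the map $d\mapsto\sum_iN^id\otimes\lambda^i/(v(t)^i\,i!)$ identifies $D\otimes B_I$ with $\cE(D)_I$, and
\begin{equation}\label{eq:comparison}
\cE(D)_I\otimes_{B_I}B_{I,\log}=D\otimes_{\Qb}B_{I,\log}.
\end{equation}
In the other direction, for an $H$-equivariant vector bundle $\cE$, we let $\bD_I(\cE)$ be the space of those elements of $\cE_I\otimes_{B_I}B_{I,\log}$ which are fixed by some open subgroup of $H\cap\cI$.

\begin{theorem}\label{thm:main}
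The space $\bD(\cE)=\bD_I(\cE)$ does not depend on $I$, and it is naturally a $(\varphi,N,H)$-module. The functors $D\mapsto\cE(D)$ and $\cE\mapsto\bD(\cE)$ are quasi-inverse tensor equivalences between $(\varphi,N,H)$-modules and $H$-equivariant vector bundles on $X$.
\end{theorem}

\subsection{Proof of the classification}

We use the following results of \cite[\S8.2]{FF}. Every vector bundle on $X$ has a unique Harder--Narasimhan filtration. A semi-stable bundle is isomorphic to $\cE(D_0)$ for an isoclinic isocrystal $D_0$ over $\Qb$, with $N=0$, and its automorphism group is $\Aut(D_0,\varphi)$.

\begin{lemma}\label{lem:basis}
For every $H$-equivariant vector bundle $\cE$ and every interval $I$, the module $\cE_I\otimes_{B_I}B_{I,\log}$ has a basis which is fixed by an open subgroup of $\cI$.
\end{lemma}

\begin{proof}
Put $U=H\cap\cI$. For $D_0$ as above, $\cI$ acts on $\cE(D_0)_I=D_0\otimes B_I$ through the second factor. Hence pullback by elements of $\cI$ preserves semi-stability and slopes, and $U$ preserves the Harder--Narasimhan filtration of $\cE$. On a graded piece $\cE(D_0)$, an element $g\in U$ acts as $\rho(g)\otimes g$ for a unique $\rho(g)\in\Aut(D_0,\varphi)$. The map $\rho$ is a continuous homomorphism, so it has open kernel by Proposition~\ref{prop:lie}.

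Let $J$ be an interval whose interior contains $I$. After shrinking $U$, we thus find a basis $e_1,\dots,e_d$ of $\cE_J$ in which $U$ acts by upper triangular unipotent matrices. We modify it step by step, shrinking $J$ slightly each time. Suppose that, after a unipotent triangular change of basis over $B_{J,\log}$, the vectors $e_1,\dots,e_{i-1}$ are fixed by $U$. Then
\[
ge_i-e_i=\sum_{j<i}c_j(g)e_j,
\]
where each $c_j$ is a continuous cocycle with values in some $B_{J,\log}^{\leq n}$. By Theorem~\ref{thm:poincare}(2), after shrinking $J$ and $U$ we have $c_j(g)=gb_j-b_j$. The vector $e_i-\sum_{j<i}b_je_j$ is then fixed by $U$. After $d$ steps we obtain the required basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:poincare}(1), the space $\bD_I(\cE)$ is the $\Qb$-span of any basis as in Lemma~\ref{lem:basis}. Hence
\begin{equation}\label{eq:admissible}
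\bD_I(\cE)\otimes_{\Qb}B_{I,\log}\longrightarrow\cE_I\otimes_{B_I}B_{I,\log}
\end{equation}
is an isomorphism, and restriction gives $\bD_J(\cE)\cong\bD_I(\cE)$ for $I\subset J$.

The operators $\varphi$ and $N$ commute with $H\cap\cI$, and conjugation by $H$ permutes the open subgroups of $H\cap\cI$. So $\varphi$, $N$ and $H$ act on $\bD(\cE)$, and they satisfy the required relations. The action of $H$ is continuous, since $\bD_I(\cE)$ is a finite-dimensional subspace of some $\cE_I\otimes B_{I,\log}^{\leq n}$.

Taking the kernel of $N$ in \eqref{eq:admissible} gives $\cE(\bD(\cE))\cong\cE$. Conversely, \eqref{eq:comparison} and Theorem~\ref{thm:poincare}(1) give $\bD(\cE(D))\cong D$. Both isomorphisms are natural, and compatibility with tensor products follows from \eqref{eq:admissible}.
\end{proof}

\begin{corollary}\label{cor:full}
The functor $D\mapsto\cE(D)$ identifies
\begin{enumerate}
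\item $(\varphi,N)$-modules over $\Qb$ with $\cI$-equivariant vector bundles;
\item $(\varphi,N)$-modules over $\Q_p$ with $\cG$-equivariant vector bundles;
\item $(\varphi,N)$-modules over $\Q_p$, endowed with a linear action $\eta$ of the multiplicative group $\Q_{>0}$ which commutes with $\varphi$ and satisfies $N\eta(a)=a\,\eta(a)N$, with $\cA$-equivariant vector bundles.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\cI\subset H$, then $\cI$ acts trivially on every $(\varphi,N,H)$-module, by Proposition~\ref{prop:trivial}. This gives (1). The compact subgroup $\Gal_{\Q_p}\subset\cG$ surjects onto $\cG/\cI=\Gal(k/\F_p)$. So an action of $\cG$ on $D$ is the same as a continuous semilinear action of $\Gal(k/\F_p)$. By Hilbert's Theorem 90 for $\Qb/\Q_p$, this is the same as a $\Q_p$-structure, which gives (2). For (3), Lemma~\ref{lem:parameters}(1) shows that $\cA/\cI=\Gal(k/\F_p)\times\Q_{>0}$.
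\end{proof}

\subsection{Galois representations}

Let $E/\Q_p$ be finite, and let $V$ be a $p$-adic representation of $\Gal_E$. Let $D_0$ be a $(\varphi,N,\Gal_E)$-module in Fontaine's sense, over the maximal unramified extension of $\Q_p$. We recall from \cite[\S10.3, \S10.6]{FF} that $V\otimes\cO_X$ is a $\Gal_E$-equivariant modification at $\infty$ of $\cE(D_0\otimes\Qb)$ if and only if $V$ is potentially semi-stable and $D_{\mathrm{pst}}(V)\cong D_0$. Moreover, $V$ is potentially semi-stable if and only if it is de Rham, \cite{Ber}.

\begin{theorem}\label{thm:galois}
The representation $V$ is semi-stable if and only if it extends to $\Gal_E\cdot\cI$. It is de Rham if and only if it extends to an open subgroup of $\cG$. In both cases, any equivariant bundle $\cE$ realizing the extension satisfies $\bD(\cE)\cong D_{\mathrm{pst}}(V)\otimes\Qb$.
\end{theorem}

\begin{proof}
Suppose that $V$ extends to an open subgroup $H$, by means of $\cE$. By Theorem~\ref{thm:main} we have $\cE=\cE(D)$ with $D=\bD(\cE)$. The inertia group of some finite Galois extension $E'/E$ acts trivially on $D$. By Hilbert's Theorem 90, $D$ is spanned by its $\Gal_{E'}$-invariants, so its restriction to $\Gal_E$ comes from a module $D_0$ as above. Hence $V$ becomes semi-stable over $E'$, and $D\cong D_{\mathrm{pst}}(V)\otimes\Qb$. If $\cI\subset H$, we can take $E'=E$ by Proposition~\ref{prop:trivial}.

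Conversely, suppose that $V$ becomes semi-stable over a finite Galois extension $E'/E$ with residue field $k'$. Let $D'$ be the associated $(\varphi,N,\Gal(E'/E))$-module over $W(k')[1/p]$. It suffices to extend the action of $\Gal_E$ on $D'\otimes_{W(k')}W(k)$ to the group in question. If $E'=E$, we let $\Gal_E\cdot\cI$ act through the second factor.

In general, $\Gal_E$ is a compact subgroup of $\cG$. So there is an open subgroup $H_0\subset\cG$ which fixes $k'$ and satisfies $H_0\cap\Gal_E\subset\Gal_{E'}$. It has finitely many conjugates under $\Gal_E$, and after intersecting them we may assume that $\Gal_E$ normalizes $H_0$. Then $H=\Gal_E\cdot H_0$ is an open subgroup, with a continuous homomorphism
\[
H\to H/H_0=\Gal_E/(H_0\cap\Gal_E)\to\Gal(E'/E).
\]
This homomorphism extends the projection from $\Gal_E$ and is compatible with the actions on $k'$. The diagonal action of $H$ on $D'\otimes_{W(k')}W(k)$ is the required extension.
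\end{proof}

\end{document}
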